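\documentclass[12pt]{article}
\usepackage{amsmath, amsfonts, amssymb, amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\def\R{\mathbb R} \def\Z{\mathbb Z} \def\C{\mathbb C} \def\Hy{\mathbb H}
\begin{document}

\title{Closed geodesics of equal length\\
in cusped hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We show that the length spectrum of every noncompact hyperbolic manifold
of finite volume, in any dimension, has unbounded multiplicities: there
are arbitrarily large $\ell$ for which at least $\exp(\ell/(3\log \ell))$
primitive closed geodesics have length $\ell$. The same holds in the other
geometries of rank one. If the dimension is at least $3$ and one cusp has
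a torus as cross-section, as in every orientable cusped $3$-manifold,
we find $\exp(3\ell/(10\log \ell))$ closed geodesics of length $\ell$ which
are moreover simple and pairwise disjoint.
\end{abstract}

\section{Introduction}

For a generic metric of negative curvature, distinct closed geodesics have
distinct lengths. Hyperbolic metrics behave differently. Using the trace
identities in $SL(2,\C)$ found by Horowitz \cite{Ho}, Randol \cite{Ran}
proved that a compact hyperbolic surface has arbitrarily large families of
closed geodesics of one length. The method produces multiplicities growing
like a power of the length; see \cite{Bu}, \S 3.7. Masters \cite{Ma} proved
that multiplicities are also unbounded for hyperbolic $3$-manifolds. As far
as we know, the corresponding question in dimensions $n\geq 4$ has remained
open, unless the manifold is assumed to be arithmetic or to contain suitable
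totally geodesic submanifolds. The obstacle is the lack of identities of
Horowitz's kind for larger matrices; see \cite{LLM} for a discussion.

Much less is known about the multiplicities of {\it simple} closed
geodesics. Schmutz Schaller \cite{Sch} conjectured that on a once-punctured
torus at most six of them have the same length. This contains the uniqueness
conjecture for Markov numbers, and even boundedness is not known; see
\cite{MP}. In dimension $3$ the existence of simple closed geodesics is
already a nontrivial matter. It was studied by Adams, Hass and Scott
\cite{AHS}, and Kuhlmann \cite{Ku} showed that every orientable cusped
$3$-manifold of finite volume has infinitely many. Her geodesics follow a
shortest arc from a cusp to itself and close up after a long excursion into
the cusp.

In this paper we settle the question of unbounded multiplicities for all
noncompact manifolds of finite volume. We also show that, from dimension $3$
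onwards, no bound of the kind conjectured by Schmutz Schaller can hold in the
presence of a torus cusp. We borrow Kuhlmann's idea of following a shortest
arc, but our geodesics run along the arc twice and make an excursion at each
end. If the excursions wind $a$ and $b$ times in two fixed directions, then
the length depends only on the product $ab$. This is the familiar formula for
the trace of a product of two opposite unipotent matrices, and it remains
valid in every dimension.

In \S 2 we fix notation and recall the facts about cusps that we need. The
geodesics are constructed in \S 3, where we show that the depths of the
excursions tell them apart. The multiplicities thus grow at least as fast as
the divisor function; see Theorem~\ref{mult}.

In \S 4 we show that, for a suitable choice of the two directions, the lifts
of these geodesics which come close to each other lie in parallel planes or
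are concentric semicircles. This gives arbitrarily large families of simple,
pairwise disjoint closed geodesics with the same length and holonomy; see
Theorem~\ref{simple} and its corollaries. In \S 5 the result of \S 3 is carried
over to complex, quaternionic and octonionic hyperbolic manifolds; see
Theorem~\ref{rankone}.

The cusp is essential to the argument. We prove nothing about compact
manifolds, for which the question in dimensions $n\geq 4$ remains open, nor
about simple geodesics on surfaces.

\section{Preliminaries on cusps and horoballs}

Let $n\geq 2$ and let $\Hy^n=\{(u,t)\mid u\in \R^{n-1},\, t>0\}$ be the upper
half-space with the metric of curvature $-1$. We call $u$ the {\it projection}
and $t$ the {\it height} of the point $(u,t)$. Until the end of \S 4, $\Gamma$ is a
torsion-free discrete group of isometries of $\Hy^n$ such that
$M=\Gamma\backslash \Hy^n$ is noncompact and of finite volume.

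If $A$ is the axis of a loxodromic element of $\Gamma$, its stabilizer in
$\Gamma$ is infinite cyclic. By a {\it closed geodesic} we mean the image of
such an $A$ in $M$. Its {\it length} and {\it holonomy} are the translation
length and the conjugacy class of the rotational part of a generator of the
stabilizer. Thus closed geodesics are always primitive, and the two
orientations are not counted separately. The closed geodesic is {\it simple}
if any two $\Gamma$-translates of $A$ which meet are equal.

We recall some standard facts (see \cite{Rat}). For each cusp of $M$ there is
a closed horoball $H$, centred at a corresponding parabolic fixed point, such
that the distinct members of
$${\cal H}=\{\gamma H\mid \gamma\in\Gamma\}$$
are pairwise disjoint. The family $\cal H$ is infinite and locally finite.
The stabilizer of $H$ acts on the horosphere $\partial H$ as a cocompact
discrete group of Euclidean isometries. By Bieberbach's theorem the
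translations in it form a lattice of rank $n-1$. The cusp is called a
{\it torus cusp} if the stabilizer consists of translations only.

We fix a cusp and such a family $\cal H$. The {\it depth} of a point lying in
a member of $\cal H$ is its distance from the boundary of that member; all
other points have depth $0$. Depth is $\Gamma$-invariant, so it is also a
function on $M$.

By cocompactness and local finiteness there are distinct $H_1,H_2\in\cal H$
whose distance $d>0$ is the least possible. Let $\tau$ be the complete geodesic
joining their centres, and let $\sigma\subset\tau$ be the segment of length $d$
between them. The following lemma is well known, and we include the proof.

\begin{lemma}\label{arc}
The geodesic $\tau$ meets no member of $\cal H$ other than $H_1$ and $H_2$, and
$\gamma\tau\cap\tau=\emptyset$ for every $\gamma\neq 1$ in $\Gamma$.
\end{lemma}

\begin{proof}
A third member meeting $\tau$ would contain an interior point of $\sigma$, and
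would be at distance less than $d$ from $H_1$. This proves the first assertion.

If $\gamma\tau=\tau$ then $\gamma$ preserves $\{H_1,H_2\}$. It then fixes the
midpoint of $\sigma$, and so $\gamma=1$. Suppose now that $\gamma\tau\neq\tau$ and
that $\xi\in\gamma\tau\cap\tau$. If $\xi$ were in a member of $\cal H$, both
geodesics would pass through $\xi$ and end at the centre of that member, and
they would coincide. So $\xi$ is interior to both $\sigma$ and $\gamma\sigma$.
Follow each of these segments from $\xi$ to its nearer end. This gives two
perpendiculars from $\xi$ to members of $\cal H$, each of length at most $d/2$.
They lie on different geodesics. Hence the two members are distinct, and the
distance between them is strictly less than $d$, which is a contradiction.
\end{proof}

Since $\sigma$ is compact, we can choose an open neighbourhood $V$ of $\sigma$
such that
\begin{equation}\label{V}
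\begin{array}{l}
V \mbox{ meets no member of ${\cal H}$ other than $H_1$ and $H_2$, and}\\[1mm]
\gamma V\cap V=\emptyset \mbox{ for all $\gamma\neq 1$ in $\Gamma$.}
\end{array}
\end{equation}

Let $\iota$ be the inversion in the unit sphere. After conjugating $\Gamma$
we may assume that $H_1=\{t\geq h\}$ for some $h>1$ and that $H_2=\iota H_1$.
Then $\tau$ is the vertical geodesic over $0$. For $v\in\R^{n-1}$ let $T_v$ be the
translation $(u,t)\mapsto(u+v,t)$, and let $S_v=\iota T_v\iota$. These preserve
$H_1$ and $H_2$ respectively, and
$$\Lambda_1=\{v\mid T_v\in\Gamma\}\quad\mbox{and}\quad
\Lambda_2=\{v\mid S_v\in\Gamma\}$$
are lattices in $\R^{n-1}$.

\section{Closed geodesics with two excursions}

Fix nonzero vectors $x\in\Lambda_1$ and $y\in\Lambda_2$. For positive integers
$a,b$ we set
$$g(a,b)=T_{ax}S_{by}\in\Gamma.$$
Conjugation by the dilation of ratio $r>0$ takes $T_v$ to $T_{rv}$ and $S_v$ to
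$S_{v/r}$. Therefore {\it the conjugacy class of $g(a,b)$ in the full isometry
group of $\Hy^n$ depends only on $N=ab$.}

To describe the axis, choose a $2$-dimensional subspace of $\R^{n-1}$
containing $x$ and $y$, and identify it with $\C$ by a linear isometry. (If
$n=2$ we use $\R\subset\C$ instead, and all the quantities below are real.)
The half-space lying over this subspace is totally geodesic, and is preserved
by $T_x$, $T_y$ and $\iota$. On its boundary $\iota(z)=1/\bar z$, so $g(a,b)$ acts
on it as the matrix
$$\begin{pmatrix}1&ax\\0&1\end{pmatrix}
\begin{pmatrix}1&0\\ b\bar y&1\end{pmatrix}
=\begin{pmatrix}1+N\mu&ax\\ b\bar y&1\end{pmatrix},
\quad\mbox{where } \mu=x\bar y.$$
We assume from now on that $N|\mu|\geq 8$. Let $\omega=\omega_N$ be the square
root of $1+4/(N\mu)$ with positive real part. Since $|\omega+1|\geq 1$,
\begin{equation}\label{omega}
|\omega-1|\leq \frac 4{N|\mu|}\leq\frac12.
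\end{equation}

\begin{proposition}\label{axis}
With the above notation the following hold.

i) The element $g(a,b)$ is loxodromic. Its translation length is
$\ell_N=2\log|\lambda_N|$, where
$\lambda_N=1+\frac12N\mu(1+\omega)=N\mu+2+O(1/N)$.

ii) Its attracting and repelling fixed points $z_+$ and $z_-$ satisfy
$$z_\pm=\frac{ax}2(1\pm\omega),\qquad
\iota(z_\pm)=-\frac{by}2(1\mp\bar\omega).$$

iii) $|z_-|=|z_+-ax|\leq \dfrac 2{b|y|}$ and
$|\iota(z_+)|=|\iota(z_-)+by|\leq\dfrac 2{a|x|}$.
\end{proposition}

\begin{proof}
The fixed points are the roots of $b\bar yz^2-N\mu z-ax=0$, which are the
numbers $z_\pm$ in (ii). Their product is $-ax/(b\bar y)$, and this gives the
formula for $\iota(z_\pm)$. The derivative of $g(a,b)$ at $z_+$ is
$(b\bar yz_++1)^{-2}=\lambda_N^{-2}$, and $|\lambda_N|\geq 5$ by (\ref{omega}).
This proves (i) and (ii). Assertion (iii) follows from (ii) and (\ref{omega}).
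\end{proof}

We denote by $A(a,b)$ the axis of $g(a,b)$, oriented from $z_-$ to $z_+$, and by
$c(a,b)$ its image in $M$. By (ii), $A(a,b)$ is a semicircle with centre $ax/2$
and radius $a|x\omega|/2$, while $\iota A(a,b)$ is a semicircle with centre $-by/2$
and radius $b|y\omega|/2$.

\begin{proposition}\label{four}
There is a constant $a_0$ such that the following holds for all $a,b\geq a_0$.
Let $A=A(a,b)$ and $A'=T_{-ax}A$. Then there are open arcs $I\subset A\cap V$ and
$I'\subset A'\cap V$, meeting no member of $\cal H$, such that
$$A\cap H_2,\quad I,\quad A\cap H_1,\quad T_{ax}I'$$
are consecutive nonempty arcs of $A$, whose union is a half-open fundamental
segment for the action of $g(a,b)$ on $A$.
\end{proposition}

\begin{proof}
Write $g=g(a,b)$. Since $gA=A$ we also have $A'=S_{by}A$. The geodesic $A$ runs
from $z_-$ to $z_+$, and $A'$ runs from $-z_+$ to $-z_-$. By
Proposition~\ref{axis}(iii), $z_-\to0$ and $z_+\to\infty$ as
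$\min(a,b)\to\infty$. Hence, uniformly on compact sets, $A$ converges to $\tau$
oriented upwards and $A'$ converges to $\tau$ oriented downwards.

Choose a compact segment of $\tau$ in $V$ with one end in the interior of $H_1$
and the other in the interior of $H_2$. Approximating it, we see that for $a,b$
large enough $A$ has a segment in $V$ going from $H_2$ to $H_1$, and $A'$ has a
segment in $V$ going from $H_1$ to $H_2$. Horoballs are convex, and neither
geodesic ends at $0$ or $\infty$. So each of $A$, $A'$ meets each of $H_1$, $H_2$
in a compact arc. Let $I$ and $I'$ be the open arcs of $A$ and $A'$ between
the two horoballs. They lie in $V$, and by (\ref{V}) they meet no member of
$\cal H$.

The arc $T_{ax}I'$ of $A$ is preceded by $T_{ax}(A'\cap H_1)=A\cap H_1$. It is
followed by
$$T_{ax}(A'\cap H_2)=T_{ax}S_{by}(A\cap H_2)=g(A\cap H_2).$$
Thus the four arcs run from the initial point of $A\cap H_2$ to its image
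under $g$, as required.
\end{proof}

\begin{proposition}\label{distinct}
Let $N$ be given. The closed geodesics $c(a,b)$ with $ab=N$, $a,b\geq a_0$ and
$a|x|<b|y|$ are distinct. They all have length $\ell_N$ and the same holonomy.
\end{proposition}

\begin{proof}
The depth of a point of $H_1$ at height $t$ is $\log(t/h)$, and depths in $H_2$
are found by applying $\iota$. So the greatest depths on $A\cap H_1$ and on
$A\cap H_2$ are
$$\log\frac{a|x\omega|}{2h}\quad\mbox{and}\quad\log\frac{b|y\omega|}{2h},$$
and each is attained at just one point. The other two arcs in
Proposition~\ref{four} have depth $0$. As $a|x|<b|y|$, the second number is the
maximum of the depth on $c(a,b)$. Since $\omega$ depends only on $N$, this
maximum determines $b$, and the closed geodesics are distinct.

Write $g(a,b)=\gamma^j$, where $j\geq1$ and $\gamma$ generates the stabilizer of
$A$. The maximum of the depth is then attained at least $j$ times on a half-open
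fundamental segment for $g(a,b)$. It is attained only once, so $j=1$. Thus the
length and holonomy of $c(a,b)$ are those of $g(a,b)$, and we have seen that these
depend only on $N$.
\end{proof}

Let $N_k$ be the product of the first $k$ primes. The prime number theorem gives
$\log N_k\sim k\log k$, and Proposition~\ref{axis}(i) gives
$\ell_N\sim 2\log N$. Hence
\begin{equation}\label{k}
k\sim\frac{\ell}{2\log\ell}\quad\mbox{for }\ell=\ell_{N_k},\mbox{ as }k\to\infty.
\end{equation}

\begin{theorem}\label{mult}
Let $M$ be a noncompact hyperbolic manifold of finite volume and of dimension
$n\geq2$. Then there are arbitrarily large $\ell$ such that $M$ has at least
$\exp(\ell/(3\log\ell))$ primitive closed geodesics of length $\ell$, all with the
same holonomy.
\end{theorem}

\begin{proof}
Choose $x$ and $y$ with $|x|<|y|$. Proposition~\ref{distinct} then applies to
every divisor $a$ of $N_k$ with $a_0\leq a\leq\sqrt{N_k}$, and there are at least
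$2^{k-1}-a_0$ of these. The theorem follows from (\ref{k}), since
$\frac12\log2>\frac13$.
\end{proof}

\section{Simplicity and disjointness}

In this section $n\geq3$, and the cusp fixed in \S 2 is a torus cusp. Thus the
stabilizer of $H_1$ is $\{T_v\mid v\in\Lambda_1\}$. Both excursions of $c(a,b)$ take
place in this cusp, so we begin by comparing the coordinates at the two ends of
$\tau$.

Let $\gamma_0\in\Gamma$ satisfy $\gamma_0H_2=H_1$, and put $\varphi=\gamma_0\iota$.
This isometry preserves $H_1$. It therefore has the form
$$\varphi(u,t)=(Ru+p,\,t),$$
with $R$ orthogonal and $p\in\R^{n-1}$. Since
$T_{Rv}=\varphi T_v\varphi^{-1}=\gamma_0S_v\gamma_0^{-1}$, we have
$R\Lambda_2=\Lambda_1$. Also $p\notin\Lambda_1$. Indeed
$\gamma_0\tau=\varphi\tau=T_p\tau$, so if $T_p$ were in $\Gamma$ then
Lemma~\ref{arc} would give $\gamma_0=T_p$, and hence $H_2=H_1$.

We now choose $x$ and $y$. In a basis of $\Lambda_1$, some coordinate of $p$ is not
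an integer. As $n-1\geq2$, we may take for $x$ a basis vector corresponding to a
different coordinate. Then $x$ is primitive in $\Lambda_1$ and
$p\notin\R x+\Lambda_1$. For $y$ we take a member of a basis of $\Lambda_2$ which is
not parallel to $x$. Then $\mu=x\bar y$ is not real, and consequently $\omega$ is not
real.

The orthogonal projection of $\Lambda_1$ to $x^\perp$ has discrete image and kernel
$\Z x$, and likewise for $\Lambda_2$ and $y$. So there is a $\rho>0$ such that
\begin{align}
\mbox{dist}(v,\R x)&>2\rho &&\mbox{for all } v\in\Lambda_1\setminus\Z x,\label{s1}\\
\mbox{dist}(w,\R y)&>2\rho &&\mbox{for all } w\in\Lambda_2\setminus\Z y,\label{s2}\\
\mbox{dist}(p+v,\R x)&>2\rho &&\mbox{for all } v\in\Lambda_1.\label{s3}
\end{align}

These inequalities will separate most pairs of lifts. The remaining pairs are
handled by the next lemma.

\begin{lemma}\label{parallel}
Let $N$ be given. Any two of the geodesics $T_{jx}A(a,b)$, where $j\in\Z$ and $ab=N$,
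are equal or disjoint. The same holds for the geodesics $T_{jy}\iota A(a,b)$.
\end{lemma}

\begin{proof}
By Proposition~\ref{axis}(ii), $T_{jx}A(a,b)$ is a semicircle centred at $(j+a/2)x$
and lying over the line $(j+a/2)x+\R\,x\omega$. The direction $x\omega$ is common to
all these lines. It is not parallel to $x$, because $\omega$ is not real. So two of
the semicircles with different centres lie over distinct parallel lines, and are
disjoint. Two with the same centre are concentric in one vertical plane, and are
equal or disjoint. The second assertion is proved in the same way, the centres
being $(j-b/2)y$ and the common direction $y\bar\omega$.
\end{proof}

\begin{proposition}\label{disjoint}
There are constants $a_1$ and $\epsilon>0$ such that for every $N$ the closed
geodesics $c(a,N/a)$, where $a$ divides $N$ and $a_1\leq a\leq\epsilon N^{1/3}$, are
simple and pairwise disjoint. They have length $\ell_N$ and the same holonomy.
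\end{proposition}

\begin{proof}
Choose $a_1\geq a_0$ and $0<\epsilon<1$ such that
$$\frac2{a_1|x|}<\frac\rho2,\qquad \frac2{a_1|y|}<\rho,\qquad
\frac{4\epsilon^3|x|^2}{|y|}<\frac\rho2,\qquad \epsilon^3|x|<|y|.$$
If $N=ab=a'b'$ with $a$ and $a'$ in the stated range, then
\begin{equation}\label{cube}
a^2/b'=a^2a'/N\leq\epsilon^3 .
\end{equation}
Taking $a'=a$ we get $b\geq a\geq a_1$ and $a|x|<b|y|$. So
Proposition~\ref{distinct} shows that the closed geodesics are distinct, and gives
the last assertion. By Proposition~\ref{axis}(iii) we also know the following.

\smallskip
(a) The ends of $A(a,b)$ are within $\rho$ of $0$ and $ax$. Hence its projection lies
within $\rho$ of $\R x$.

(b) The ends of $\iota A(a,b)$ are within $\rho/2$ of $0$ and $-by$. Hence its
projection lies within $\rho/2$ of $\R y$.

\smallskip
Let $\cal L$ be the set of all $\Gamma$-translates of the axes in question. It remains
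to show that if $B,B'\in\cal L$ have a common point $\xi$, then $B=B'$.

Suppose first that $\xi$ is in no member of $\cal H$. By Proposition~\ref{four} there
is a $\gamma\in\Gamma$ such that $\gamma\xi\in V$ and $\gamma B$ is of the form $A(a,b)$
or $T_{-ax}A(a,b)$. Let $\gamma'$ be a corresponding element for $B'$. Both $\gamma\xi$
and $\gamma'\xi$ lie in $V$, so $\gamma=\gamma'$ by (\ref{V}). Thus $\gamma B$ and
$\gamma B'$ are two members of the first family in Lemma~\ref{parallel} which meet, and
therefore $B=B'$.

Now suppose that $\xi$ is in a member of $\cal H$. Applying an element of $\Gamma$, we
may assume that $\xi\in H_1$. By Proposition~\ref{four} we can write $B=\gamma A(a,b)$
with $\gamma^{-1}\xi$ in $H_1$ or in $H_2$. In the first case $\gamma H_1=H_1$, and in
the second $\gamma H_2=H_1$. Hence $\gamma=T_v$ or $\gamma=T_v\gamma_0$ for some
$v\in\Lambda_1$. As $T_v\gamma_0=\varphi T_{R^{-1}v}\,\iota$, the geodesic $B$ is of one
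of two types:
$$T_vA(a,b)\ \mbox{ with } v\in\Lambda_1,\qquad\mbox{or}\qquad
\varphi T_w\,\iota A(a,b)\ \mbox{ with } w\in\Lambda_2.$$
The same holds for $B'$, whose parameters we write with primes.

If both are of the first type, then (a) shows that $v-v'$ is within $2\rho$ of $\R x$.
By (\ref{s1}) we get $v-v'\in\Z x$, and Lemma~\ref{parallel} gives $B=B'$. If both are
of the second type, we apply $\varphi^{-1}$ and argue in the same way, using (b),
(\ref{s2}) and the second assertion of the lemma.

Finally we show that they cannot be of different types. Suppose that $B$ is of the
first type and $B'$ of the second, and let $\xi=(u,t)$. By (a), $u$ is within $\rho$ of
$\R x+\Lambda_1$. By (\ref{omega}) we have $t\leq a|x\omega|/2\leq a|x|$, while the
radius $r$ of $B'$ is at least $b'|y|/4$. Using (\ref{cube}), we see that the distance
from $u$ to the nearer end of $B'$ is
$$r-\sqrt{r^2-t^2}\leq\frac{t^2}r\leq\frac{4a^2|x|^2}{b'|y|}
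\leq\frac{4\epsilon^3|x|^2}{|y|}<\frac\rho2 .$$
By (b), both ends of $B'$ are within $\rho/2$ of $p+R\Lambda_2=p+\Lambda_1$. So $u$ is
within $\rho$ of $p+\Lambda_1$ as well as of $\R x+\Lambda_1$. This contradicts
(\ref{s3}), and completes the proof.
\end{proof}

\begin{theorem}\label{simple}
Let $M$ be a hyperbolic manifold of finite volume and of dimension $n\geq3$, having at
least one torus cusp. Then there are arbitrarily large $\ell$ such that $M$ contains at
least $\exp(3\ell/(10\log\ell))$ pairwise disjoint simple closed geodesics of length
$\ell$, all with the same holonomy.
\end{theorem}

\begin{proof}
Let $N=N_k$ and $j=\lfloor 3k/10\rfloor$. A product $a$ of $j$ distinct primes dividing
$N$ satisfies $a\geq2^j$. It also satisfies $a\leq N^{3/10+o(1)}$, since the logarithm
of the $k$th prime is asymptotic to $\log k$. So for large $k$,
Proposition~\ref{disjoint} applies to all these products. By Stirling's formula their
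number is
$$\binom kj=e^{(\kappa+o(1))k},\quad\mbox{where }
\kappa=\tfrac3{10}\log\tfrac{10}3+\tfrac7{10}\log\tfrac{10}7>0.61 .$$
The theorem now follows from (\ref{k}).
\end{proof}

\begin{corollary}
The conclusion of Theorem~\ref{simple} holds for every orientable noncompact hyperbolic
$3$-manifold of finite volume, and in particular for every hyperbolic knot or link
complement. In any dimension $n\geq3$, it holds for some finite cover of every
noncompact hyperbolic manifold of finite volume.
\end{corollary}

\begin{proof}
A closed orientable flat surface is a torus, which gives the first assertion. For the
second, view $\Gamma$ as a subgroup of $O(n,1)$. A finitely generated linear group over
$\C$ has a subgroup of finite index in which no element has a root of unity other than
$1$ as an eigenvalue (see \cite{Rag}, Theorem~6.11). An element of a cusp stabilizer
has a rotational part of finite order, whose eigenvalues are among those of the
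element. In such a subgroup it is therefore a translation.
\end{proof}

The lengths at which large multiplicities occur are themselves exponentially numerous.

\begin{corollary}
Let $M$ be as in Theorem~\ref{simple}. There is a $c>0$ such that, for every $m$ and all
sufficiently large $L$, at least $ce^{L/2}$ numbers $\ell\leq L$ occur as the common
length of $m$ pairwise disjoint simple closed geodesics.
\end{corollary}

\begin{proof}
The sum of the reciprocals of the primes diverges. So we can choose $P$ such that the
integers with at least $m$ distinct prime factors in $[a_1,P]$ have density greater than
$\frac12$. If $N$ is such an integer and $N\geq(P/\epsilon)^3$, then
Proposition~\ref{disjoint} applies with $a$ equal to each of these primes. By
Proposition~\ref{axis}(i), $|\lambda_N|=N|\mu|+C+O(1/N)$ for a constant $C$. Hence for
large $N$ the lengths $\ell_N$ are strictly increasing, and $\ell_N\leq L$ whenever
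$N\leq e^{L/2}/(2|\mu|)$. We may thus take $c=1/(4|\mu|)$.
\end{proof}

\begin{remark}
{\rm When $n=2$ the number $\omega$ is real, and all the semicircles in
Lemma~\ref{parallel} lie in one plane. The geodesics $c(a,b)$ then cross themselves many
times, so they have no bearing on Schmutz Schaller's conjecture. The hypothesis of a torus
cusp was used to list the lifts passing through a point of $H_1$. We do not know whether
it can be omitted from Theorem~\ref{simple}.}
\end{remark}

\section{Application to the other spaces of rank one}

Let $X$ be a complex or quaternionic hyperbolic space, or the octonionic hyperbolic plane,
and let $\mathbb F$ be the corresponding division algebra. We scale the metric so that
the least sectional curvature is $-1$. The following facts are standard (see \cite{Mo},
\S 19).

Every geodesic $\tau$ of $X$ lies in a unique $\mathbb F$-line $Y$. This is a totally
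geodesic subspace isometric to $\Hy^s$, where $s=\dim_\R\mathbb F$. Let $\zeta$ be an end
of $\tau$, and let $U_\zeta$ be the maximal unipotent group of isometries fixing $\zeta$.
Then the centre $Z_\zeta$ of $U_\zeta$ preserves $Y$. In a half-space model of $Y$ with
$\zeta$ at infinity, it acts faithfully as the group of horizontal translations.

Let $\Gamma$ be a torsion-free nonuniform lattice of isometries of $X$. Each cusp gives a
locally finite $\Gamma$-orbit $\cal H$ of disjoint horoballs, and if $\zeta$ is the centre
of one of them then $\Gamma\cap U_\zeta$ is a cocompact lattice in $U_\zeta$ \cite{GR}. A
lattice in a simply connected nilpotent Lie group meets the centre in a lattice
(\cite{Rag}, Chapter~II). In particular $\Gamma\cap Z_\zeta$ is infinite.

\begin{theorem}\label{rankone}
Let $X$ and $\Gamma$ be as above. Then there are arbitrarily large $\ell$ such that
$\Gamma\backslash X$ has at least $\exp(\ell/(3\log\ell))$ primitive closed geodesics of
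length $\ell$.
\end{theorem}

\begin{proof}
Define depth, $H_1$, $H_2$, $\tau$ and $V$ in $X$ as in \S 2; the proof of Lemma~\ref{arc}
is unchanged. Let $Y$ be the $\mathbb F$-line containing $\tau$, and let $\zeta_i$ be the
centre of $H_i$. Since $Y$ is totally geodesic and $\zeta_i$ is on its boundary, a Busemann
function of $X$ at $\zeta_i$ restricts to one of $Y$. Thus $H_i\cap Y$ is a horoball of
$Y$, and depths in it may be computed within $Y$.

Identify $Y$ with $\Hy^s$ so that these two horoballs are placed as in \S 2. Choose
nontrivial elements $\gamma_i\in\Gamma\cap Z_{\zeta_i}$. They act on $Y$ as $T_x$ and $S_y$
for some nonzero $x$ and $y$. Replacing $\gamma_2$ by a power, we may assume that
$|x|<|y|$. The element $\gamma_1^a\gamma_2^b$ acts on $Y$ as $g(a,b)$, so it translates the
geodesic $A(a,b)$ of $X$ by $\ell_{ab}$.

The proofs of Propositions~\ref{four} and~\ref{distinct} use only the action on $Y$, the
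first property in (\ref{V}), the $\Gamma$-invariance of depth, and the fact that the
stabilizer of an axis is cyclic. All of these hold here. Hence the elements
$\gamma_1^a\gamma_2^b$ with $ab=N_k$ and $a_0\leq a\leq b$ give at least $2^{k-1}-a_0$
distinct primitive closed geodesics of length $\ell_{N_k}$. The theorem follows from
(\ref{k}).
\end{proof}

Together with Theorem~\ref{mult}, this shows that the length spectrum of every noncompact
locally symmetric manifold of finite volume and negative curvature has unbounded
multiplicities.

\end{document}
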